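\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sb}{\mathbb S}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Ec}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{resulta}{Result A.}
\newtheorem{resultb}{Result B.}

\title[Parity and reconstruction in three-dimensional loop-soups]{Parity and reconstruction in three-dimensional Brownian loop-soups (or ``can one track free bosons in space?'')}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The renormalized occupation field of a Brownian loop-soup exists in dimensions two and three, and at intensity $1/2$ it is half the square of a Gaussian free field. Lehmkuehler, Qian and Werner showed that in the plane this field does not decide whether certain exceptional points are visited. That ambiguity leaves the closures of the clusters unchanged. We prove that in $\R^3$ the loss of information is macroscopic: two loop-soups of intensity $1/2$ that are conditionally independent given their occupation field have no cluster closure in common. The closures are not determined by the free field and the scaling limit of its sign clusters either. This answers, for the Brownian clusters, the three-dimensional part of a question of Werner. We also prove that the answer is reversed at low intensity, where an explicit rule recovers all cluster closures from the occupation field.
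\end{abstract}

\maketitle

\section{Introduction}

This paper is about how much of a three-dimensional Brownian loop-soup can be read off from its occupation field. We start with the objects involved and with what is known.

The Brownian loop-soup $\Lc$ of intensity $\alpha$, introduced in \cite{LW}, is a Poisson point process of loops whose intensity is $\alpha$ times the Brownian loop measure. In dimensions two and three the loops intersect one another. Two loops belong to the same \emph{cluster} if a finite sequence of successively intersecting loops joins them. We view a cluster as a subset of space and call its closure a \emph{closed cluster}. In the same two dimensions, the total time spent by the loops in a bounded set is infinite but can be recentered, and this defines the \emph{occupation field} $W$. For $\alpha=1/2$, Le Jan \cite{LJ} showed that $2W$ is distributed as the Wick square of the Gaussian free field (GFF). In physical terms, the loops are trajectories of free bosons and $W$ is their density.

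We say that a random variable $X$ \emph{determines the closed clusters} if two copies of $\Lc$ that are conditionally independent given $X$ almost surely have the same closed clusters. In the plane and for $\alpha=1/2$, the GFF determines the closed clusters \cite{ALS}. Lehmkuehler, Qian and Werner \cite{LQW} found that it does not determine the clusters themselves: because of a hidden parity, a thin fractal set of points is visited with conditional probability $1/2$. Changing this parity does not affect the closures, and neither does rewiring the loops at their intersection points \cite{W1}.

Werner \cite[Section 4.1]{W2} asked whether in three dimensions the loop-soup clusters, or the scaling limits of their cable-graph counterparts, are functions of the Wick square or of the GFF. The two kinds of clusters were then expected to coincide. Cai and Ding \cite{CD1,CD2} have since proved that they do not. The cable-graph clusters converge, and their limit is obtained by gluing Brownian clusters together using randomness that is not contained in the loops. In particular, the glued clusters are not a function of $W$. This leaves the question open for the Brownian clusters, which are functions of the loops and whose geometry is studied in \cite{JL,G}. Our first result answers it in a strong form (see Theorem \ref{thm1}).

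\begin{resulta}
Two loop-soups of intensity $1/2$ in $\R^3$ that are conditionally independent given their occupation field almost surely have no closed cluster in common.
\end{resulta}

Revealing everything that the cable-graph field retains in the scaling limit does not restore the closed clusters (see Theorem \ref{thm2}).

\begin{resulta}
In $\R^3$, the GFF, its square and the scaling limit of its sign clusters do not together determine the closed Brownian clusters.
\end{resulta}

Combined with \cite{CD2}, this shows that neither of the two families of clusters is a function of the other.

One could suspect that the occupation field in three dimensions is simply too rough to locate the loops. The second part of the paper shows that this is not so (see Theorem \ref{thm3}). Call a point \emph{cold} if, at all small scales $r$, the field gives mass at most a small constant times $r^2$ to a ball of size $r$ around it.

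\begin{resultb}
At all sufficiently low intensities, the occupation field in $\R^3$ determines the closed clusters. They are the maximal sets among the closures of the non-degenerate path components of the set of points that are not cold.
\end{resultb}

Reconstruction therefore breaks down as $\alpha$ increases to $1/2$, although the clusters remain bounded. We do not locate this transition, and we do not describe the full conditional law of the loops.

Section \ref{S2} contains the statements and proofs of Theorems \ref{thm1} and \ref{thm2}, and Section \ref{S3} those of Theorem \ref{thm3}. Apart from the notation of Section \ref{S2.1}, the two sections are independent.

\section{Switching parities at intensity $1/2$}\label{S2}

\subsection{Review and statement of the results}\label{S2.1}

Brownian motion has generator $\Delta$, so that $G(x,y)=1/(4\pi|x-y|)$. For an open set $U$, let $\mu^U_{x,y}$ be the measure on Brownian paths from $x$ to $y$ in $U$, of total mass $G_U(x,y)$. The loop measure is
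$$\mu=\int dx\int_0^\infty \frac{dt}{t}\,p_t(x,x)\,\Pb^t_{x,x},$$
where $\Pb^t_{x,x}$ is the law of the bridge, and $\mu_U$ is its restriction to the loops in $U$. Write $T_\gamma$ for the occupation measure of a loop $\gamma$. For bounded $f$ with compact support, $W(f)$ is the $L^2$ limit as $\eta\to0$ of the centered sum of $T_\gamma(f)$ over the loops of diameter greater than $\eta$. The loops of $\Lc$ that are contained in $U$ form the soup $\Lc_U$, whose occupation field is $W_U$.

We use the following facts.

\begin{enumerate}
\item (See \cite{LJ}.) For $k\ge1$, the measure $T(f)^k\mu_U/k!$ is the image under concatenation of
\begin{equation}\label{marks}
\frac1k\int \mu^U_{z_1,z_2}\otimes\cdots\otimes\mu^U_{z_k,z_1}\prod_{i=1}^k f(z_i)\,dz_i .
\end{equation}
Moreover,
\begin{equation}\label{laplace}
\begin{gathered}
\operatorname{Var}W(f)=\alpha\iint f(x)G(x,y)^2f(y)\,dx\,dy,\\
\log\Eb[e^{-W(f)}]=\alpha\mu\bigl(e^{-T(f)}-1+T(f)\bigr).
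\end{gathered}
\end{equation}
\item Like every Poisson process, $\Lc$ satisfies the Mecke formula and the FKG inequality \cite{LP}, as well as the BK inequality \cite{vdB}.
\item (The crossing estimate of Cai and Ding \cite{CD1}, which is incorporated in \cite{CD2}.) For $\alpha=1/2$, there exist $a>1/2$ and $C$ such that for all $r\in(0,1)$,
\begin{equation}\label{gap}
\Pb\bigl[\text{some cluster meets both } \overline B(0,r)\text{ and }\partial B(0,1)\bigr]\le Cr^{a}.
\end{equation}
Decreasing $a$ if necessary, we assume that $a<1$.
\end{enumerate}

Throughout Section \ref{S2} we take $\alpha=1/2$.

\begin{theorem}\label{thm1}
Let $\Lc$ and $\Lc''$ be two copies of the loop-soup in $\R^3$ that are conditionally independent given $W$. Almost surely, no closed cluster of $\Lc$ is a closed cluster of $\Lc''$.
\end{theorem}

For the second statement, let $\Lc_N$ be the loop-soup of intensity $1/2$ on the cable graph of $N^{-1}\Z^3$ \cite{Lu1}, with diffusive time scaling, and let $\ell_N$ be its occupation density. Then $\Lc_N$ converges in law to $\Lc$ (see \cite{SS}), in the sense that the loops of diameter greater than a given $\eta$ that meet a given ball converge as curves, together with their occupation measures.

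\begin{theorem}\label{thm2}
Let $X_N$ be a function of $\ell_N$ and of randomness independent of $\Lc_N$, with values in a fixed Polish space. If $(\Lc_N,X_N)$ converges in law to $(\Lc,X)$ along a subsequence, then $(W,X)$ does not determine the closed clusters of $\Lc$.
\end{theorem}

Result A.2 is the case where $X_N$ consists of the cable-graph GFF in Lupu's coupling \cite{Lu1} and of its sign clusters.

The idea of the proofs is as follows. In a domain with a handle, an even number of turns through the handle is at least as likely as an odd number, whatever the occupation field. So every odd configuration has even partners with the same field. An odd loop needs only a \emph{single} strand to cross a shell of aspect ratio $1/r$, and this costs $r^{1/2}$. By \eqref{gap}, a crossing by a cluster in an even configuration should be much more expensive. There are then too few even configurations with a crossing for all the partners to have one.

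The difficulty is that the odd loop has to come back. We let it return through a thin pipe, which hardly affects the exponent $1/2$ outside. We then remove the cost of the pipe by weighting the law with a function of the occupation field. Such a weight does not change conditional laws given the field.

\subsection{A domain with a pipe}\label{S2.2}

We write $x=e^t\omega$ with $(t,\omega)\in\R\times\Sb^2$. Let $\Omega_0\subset\Sb^2$ be the open cap of angular radius $\theta$ around the north pole, and let $\Omega_1$ be the complement of the closed cap of radius $2\theta$. Put
$$m_i=\bigl(\lambda_1(\Omega_i)+1/4\bigr)^{1/2},\qquad i=0,1,$$
where $\lambda_1$ is the first Dirichlet eigenvalue. Points are polar on $\Sb^2$, so $m_1\to1/2$ as $\theta\to0$. We fix $\theta$ such that
\begin{equation}\label{theta}
m_1<a .
\end{equation}
For a large integer $n$, we define
\begin{itemize}
\item the \emph{pipe} $(-n,n)\times\Omega_0$,
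\item the \emph{bulk} $(-n,n)\times\Omega_1$,
\item the \emph{wall} $[-n,n]\times(\Sb^2\setminus(\Omega_0\cup\Omega_1))$.
\end{itemize}
Let $U$ be the shell $\{|t|<n+1\}$ with the wall removed. In $U$, the pipe and the bulk communicate only through their two ends. In the rest of Section \ref{S2}, the constants $c,C$ do not depend on $n$.

An excursion of a loop of $U$ inside the bulk is a \emph{traversal} if its two endpoints lie at opposite ends of the bulk. A loop, or a family of loops, is \emph{even} or \emph{odd} according to its number of traversals, and we write $\sigma=1$ or $\sigma=-1$ accordingly. An odd loop meets every section $\{t\}\times\Omega_1$ with $|t|<n$, and it also meets $\{t>n\}$. The odd loops have finite $\mu_U$-mass, and their total duration is $\mu_U$-integrable.

The next lemma plays the role of the odd/even identity in \cite[Section 3]{LQW}. It comes from the isomorphism between signed loop measures and twisted free fields \cite{LJ,KL,Lu2}. We include the short proof.

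\begin{lemma}\label{even}
Almost surely, $\Pb[\Lc_U\text{ is even}\mid W_U]\ge1/2$.
\end{lemma}

\begin{proof}
Cut two copies of $U$ along $\{0\}\times\Omega_1$ and glue them crosswise. A loop lifts to a loop of this double cover exactly when it is even. Restricting the Green operator of the cover to the functions that change sign when the sheets are exchanged gives a positive operator $G^\sigma$ on $L^2(U)$, with $|G^\sigma(x,y)|\le G(x,y)$. This kernel is square integrable, so the centered Gaussian field $\psi$ with covariance $G^\sigma$ has a Wick square. For $f$ with small supremum norm, \eqref{marks} gives
$$\log\Eb\bigl[e^{-\frac12:\psi^2:(f)}\bigr]=\frac12\sum_{k\ge2}\frac{(-1)^k}{k}\operatorname{Tr}(G^\sigma f)^k=\frac12\mu_U\bigl(\sigma\,(e^{-T(f)}-1+T(f))\bigr).$$
Hence, by the exponential formula for Poisson processes,
\begin{align*}
\Eb\bigl[\sigma(\Lc_U)e^{-W_U(f)}\bigr]&=\exp\Bigl(\tfrac12\mu_U\bigl(\sigma e^{-T(f)}-1+T(f)\bigr)\Bigr)\\
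&=e^{-\mu_U(\mathrm{odd})}\,\Eb\Bigl[\exp\bigl(-\tfrac12:\!\psi^2\!:(f)+\mu_U(T(f);\mathrm{odd})\bigr)\Bigr].
\end{align*}
The last expression is the Laplace transform of a positive measure. Therefore $\Eb[\sigma(\Lc_U)\mid W_U]\ge0$.
\end{proof}

For a family $\mathcal M$ of loops in $\R^3$, let $Z(\mathcal M)$ be the closure of the union of $\{t>n\}$ and of all clusters of $\mathcal M$ that meet $\{t>n\}$. This set depends only on the loops that meet the ball $\overline B(0,e^n)$. We say that $\mathcal M$ \emph{spans} if $Z(\mathcal M)$ meets $\{t\}\times\Omega_1$ for every rational $t\in(-n,n)$. Both theorems will follow from the next statement.

\begin{proposition}\label{gadget}
The following holds for all large $n$. Let $(\Lc_U,\Lc'_U)$ be a coupling of two loop-soups in $U$ that have the same occupation field and satisfy $\Pb[\Lc_U'\text{ is even}\mid\Lc_U]\ge1/2$. Let $\Rc$ be an independent soup of the loops of $\R^3$ that are not contained in $U$. Then
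$$\Pb\bigl[\Lc_U\text{ is odd and }\Lc'_U\cup\Rc\text{ does not span}\bigr]>0 .$$
\end{proposition}

\subsection{Removing the cost of the pipe}

For a family of loops in $U$, let $X_-$ be the supremum of $t+n$ over all excursions in the bulk that start and end at $t=-n$, with $X_-=0$ if there is none. Define $X_+$ symmetrically at the other end. These are the depths to which the family enters the bulk without traversing it.

\begin{lemma}\label{extra}
For all large $n$, there is a bounded function $V\ge0$ supported in the pipe such that $\Eb[e^{W_U(V)}]<\infty$ and such that the Poisson process $\Ec$ of intensity $\frac12(e^{T(V)}-1)\mu_U$ satisfies
\begin{gather}
\Pb[\Ec\text{ has a traversal}]\ge ce^{-2m_1n},\qquad \Pb[\Ec\text{ has at least two traversals}]\le Ce^{-2n},\label{trav}\\
\Eb\bigl[e^{a(X_-(\Ec)+X_+(\Ec))}\bigr]\le C.\label{depth}
\end{gather}
\end{lemma}

\begin{proof}
We have $\Delta(|x|^{-1/2}g)=|x|^{-5/2}(\partial_t^2+\Delta_{\Sb^2}-1/4)g$. Up to a time-change, the measures $\hat\mu_{x,y}=|x|^{1/2}|y|^{1/2}\mu^U_{x,y}$ are thus the path measures of Brownian motion on the cylinder, killed at rate $1/4$ and on leaving $U$. Let $\hat G(x,y)$ be their total mass. We use three standard properties of this process.

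\begin{itemize}
\item It reaches a level at $t$-distance $s$ from its starting point with probability at most $e^{-s/2}$. Also, $\hat G(x,y)\le C$ whenever $|t(x)-t(y)|\ge1$.
\item Fix a small closed ball $J$ in the pipe, centered on the axis at $t=0$, and put $q=e^{-m_0n}$. From any $z\in J$, the process leaves the pipe through one of its ends with probability at most $Cq$. For each of the two ends, it leaves through the central disc of angular radius $\theta/2$ with probability at least $cq$.
\item If $y$ and $y'$ lie in these two opposite central discs, then the paths that contain a traversal have $\hat\mu_{y,y'}$-mass at least $ce^{-2m_1n}$.
\end{itemize}
The last two follow by separation of variables in $\R\times\Omega_0$ and $\R\times\Omega_1$. In the third, moving between the pipe and the bulk costs only a constant, since the geometry near the ends does not depend on $n$.

\smallskip
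\emph{Choice of $V$.} Take $V=\lambda|x|^{-2}\one_J$, and let $K$ be the operator on $L^2(J,dt\,d\omega)$ with kernel $\lambda\hat G$. By monotonicity in the domain, $\|K\|/\lambda$ lies between two positive constants. As $\|K\|$ increases from $0$ to $1$, the sum
$$\Theta=\sum_{k\ge0}\langle 1,K^k1\rangle$$
increases continuously from $\langle1,1\rangle$ to $\infty$, because the top eigenfunction is non-negative. We choose $\lambda$ so that $\Theta=q^{-2}$. For large $n$ this forces $1/2\le\|K\|<1$. Hence $c\le\lambda\le C$, and
$$\log\Eb[e^{W_U(V)}]=\frac12\sum_{k\ge2}\frac{\operatorname{Tr}K^k}{k}<\infty .$$

By \eqref{marks}, we can view the loops of $\Ec$ as cyclic sequences of $k\ge1$ \emph{segments} from $J$ to $J$, with intensity
$$\frac{\lambda^k}{2k}\int_{J^k}\hat\mu_{z_1,z_2}\otimes\cdots\otimes\hat\mu_{z_k,z_1},$$
the integral being with respect to volume on the cylinder. Every excursion in the bulk lies within a single segment. For a set $A$ of paths, put $K_A(z,z')=\lambda\hat\mu_{z,z'}(A)$. The number $N_A$ of segments in $A$ has mean $\frac12\sum_{k\ge0}\operatorname{Tr}(K_AK^k)$, where traces are integrals of kernels over the diagonal. Consequently
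\begin{equation}\label{first}
\tfrac12\Theta\inf K_A\le\Eb[N_A]\le\tfrac12\Theta\sup K_A .
\end{equation}
Similarly, the mean number of ordered pairs of distinct segments in $A\times A'$ is
\begin{equation}\label{second}
\Eb[N_A]\,\Eb[N_{A'}]+\frac12\sum_{j,k\ge0}\operatorname{Tr}(K_AK^jK_{A'}K^k)\le\Theta^2\sup K_A\,\sup K_{A'} .
\end{equation}

\smallskip
\emph{Estimates for one segment.} Cut a segment that leaves the pipe at its first and last times outside the pipe. The first part and the reversed last part are distributed as the process run until it leaves the pipe, at points $y$ and $y'$. The middle part is distributed according to $\hat\mu_{y,y'}$.

Consider the following types of bulk excursions, each with a weight $w$:
\begin{itemize}
\item traversals, with $w=e^{-n}$;
\item for each end and each integer $j\ge1$, excursions from that end to itself of depth at least $j$, with $w=e^{-j}$.
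\end{itemize}
To make such an excursion, the process has to visit the end in question and then travel a $t$-distance $2n-1$, or $j+(j-1)$, arriving at distance at least $1$ from both ends. Apply the strong Markov property at these successive hitting times. We get $K_A\le Cq^2w$ if $A$ requires an excursion of a type with weight $w$. We get $K_A\le Cq^2ww'$ if $A$ requires two distinct excursions of types with weights $w$ and $w'$.

Since $\Theta q^2=1$, it follows from \eqref{first} and \eqref{second} that $\Ec$ contains an excursion of a given type with probability at most $Cw$, and two distinct excursions of given types with probability at most $Cww'$. This proves the second bound in \eqref{trav}. It also gives
$$\Pb[X_-\ge j,\ X_+\ge j']\le Ce^{-j-j'}\qquad (j,j'\ge0),$$
which implies \eqref{depth} because $a<1$.

Finally, let $A$ be the set of segments that contain a traversal. Then $\inf K_A\ge cq^2e^{-2m_1n}$, so that
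$$\Pb[N_A\ge1]\ge\Eb[N_A]-\Eb[N_A(N_A-1)]\ge ce^{-2m_1n}-Ce^{-2n}.$$
As $m_1<1$, the first bound in \eqref{trav} follows.
\end{proof}

\subsection{Proof of Proposition \ref{gadget}}

Let $\Qb$ be the probability measure with density proportional to $e^{W_U(V)}$. Since the two soups have the same field, each of $\Lc_U$ and $\Lc_U'$ is under $\Qb$ a Poisson process of intensity $\frac12e^{T(V)}\mu_U$. Each is thus distributed as $\Lc^0_U\cup\Ec$, where $\Lc^0_U$ is an ordinary soup independent of $\Ec$. The process $\Rc$ keeps its law and remains independent. We write $\Lc^0=\Lc^0_U\cup\Rc$, which is an ordinary soup in $\R^3$.

Let $\mathcal N$ be the event that no cluster of $\Rc$ meets both the closure of the pipe and the closure of the bulk. These two compact sets are at positive distance. Cover the first with finitely many balls, so small that by \eqref{gap} each is connected to the second with probability at most $1/2$. The FKG inequality gives $\Pb[\mathcal N]>0$.

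\smallskip
\emph{Odd configurations.} If a loop of $\Lc^0_U$ has a traversal, then a cluster of $\Lc^0$ crosses $\{|t|\le n\}$. By \eqref{gap} and scaling, such a crossing has probability at most $Ce^{-2an}$. Together with \eqref{trav} and \eqref{theta}, this shows that for large $n$ the family $\Lc_U^0\cup\Ec$ has exactly one traversal with probability at least $ce^{-2m_1n}$. The density of $\Qb$ is a function of $\Lc_U$, so the hypothesis on the coupling gives
\begin{equation}\label{lower}
\Qb\bigl[\mathcal N,\ \Lc_U\text{ odd},\ \Lc_U'\text{ even}\bigr]\ge c\,\Pb[\mathcal N]\,e^{-2m_1n}.
\end{equation}

\smallskip
\emph{Even configurations that span.} We now prove that
\begin{equation}\label{upper}
\Qb\bigl[\mathcal N,\ \Lc_U'\text{ even},\ \Lc'_U\cup\Rc\text{ spans}\bigr]\le C\,\Pb[\mathcal N]\,ne^{-2an}.
\end{equation}
We may take $\Lc'_U=\Lc^0_U\cup\Ec$ here. Put $t_-=-n+X_-(\Ec)$, $t_+=n-X_+(\Ec)$ and $l=t_+-t_-$. Let $Y_-\ge0$ be the supremum of the $t$-distances by which clusters of $\Lc^0$ meeting $\{t\le t_-\}$ extend beyond $t_-$. Define $Y_+$ in the same way from $\{t\ge t_+\}$. We claim that the event in \eqref{upper} implies one of the following:
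\begin{enumerate}
\item[(a)] a cluster of $\Lc^0$ crosses $\{|t|\le n\}$;
\item[(b)] $\Ec$ has at least two traversals;
\item[(c)] $Y_-+Y_+\ge l$.
\end{enumerate}

Suppose that (a) and (b) fail and that $l>0$. By parity, $\Ec$ has no traversal. All its loops visit $J$, so inside the shell $S=\{t_-<t<t_+\}$ they stay in the pipe. Take a point $y$ of $S$ that lies in the bulk and in a cluster of $\Lc^0\cup\Ec$ meeting $\{t>n\}$. Follow finitely many loops from $y$ until the first exit from $S$.

This path cannot reach the pipe. It would have to cross the wall, which only loops of $\Rc$ can meet, and $\mathcal N$ forbids this. So the path uses only loops of $\Lc^0$, and therefore $t(y)\le t_-+Y_-$ or $t(y)\ge t_+-Y_+$. The same alternative holds for limits of such points $y$. Since $\Lc^0\cup\Ec$ spans, (c) follows.

Given $\Ec$, the event (c) implies that either a single cluster of $\Lc^0$ crosses $S$, or two distinct clusters extend by at least $i$ and $j$ from the two sides. Here $(i,j)$ ranges over at most $Cn$ pairs of integers with $i+j\ge l-2$. By \eqref{gap} and the BK inequality, (c) has conditional probability at most $Cne^{-al}$. This bound is trivially true if $l\le0$. By \eqref{depth}, (c) therefore has probability at most $Cne^{-2an}$, and the same bound holds for (a) and (b).

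Given $\Ec$, the three events are increasing in $\Lc^0$, whereas $\mathcal N$ is decreasing. The FKG inequality yields \eqref{upper}.

Since $m_1<a$, the bound \eqref{lower} exceeds \eqref{upper} for large $n$. The event of the proposition thus has positive probability under $\Qb$, and hence under $\Pb$. \qed

\subsection{Proof of Theorem \ref{thm1}}

We place infinitely many copies of $U$ next to a given loop. Fix $n$ as in Proposition \ref{gadget}, a unit vector $w$, and a similarity that maps $B(0,e^{n+1})$ onto $B(w,1/4)$. Compose it with the dilation by $4^{-k}$, for $k\in\Z$, and let $U_k$, $B_k$ and $B_k^+$ be the images of $U$, $\overline B(0,e^n)$ and $\overline B(0,e^{n+1})$. The balls $B_k^+$ are disjoint.

Let $\mathcal G$ be the $\sigma$-field generated by all the fields $W_{U_k}$ and by the loops contained in none of the $U_k$. Construct $\Lc'$ by resampling each $\Lc_{U_k}$ given $W_{U_k}$, using independent uniform variables $\xi_k$ and the same rule at every scale. Then $W$ is $\mathcal G$-measurable, and $\Lc$ and $\Lc'$ are conditionally i.i.d.\ given $\mathcal G$.

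\smallskip
\emph{Resampling changes the closed cluster of a loop through the origin.} Let $\beta$ be the union of two Brownian paths from the origin, independent of each other and of everything else. Let $A_k$ be the event that
\begin{enumerate}
\item[(i)] $\beta$ avoids $B_k^+$;
\item[(ii)] $\Lc_{U_k}$ is odd and $\Lc'$ does not span in the $k$-th copy;
\item[(iii)] some loop of $\Lc$ contained in $B(0,2\cdot4^{-k})\setminus B_k$ meets both $\beta$ and an odd loop of $\Lc_{U_k}$.
\end{enumerate}

Condition (i) has positive probability. So does (ii), by Lemma \ref{even} and Proposition \ref{gadget}. It involves only $\Lc_{U_k}$, $\Lc'_{U_k}$ and the other loops that meet $B_k$, and the latter are common to $\Lc$ and $\Lc'$. On (i), the loops sought in (iii) belong to none of these families. They have positive mass, since they only need to hit two non-polar subsets of a connected open set. Hence $\Pb[A_k]>0$.

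Dilation by $4$ acts in a mixing way on each of the independent objects $\Lc$, $\beta$ and $(\xi_k)$. By the ergodic theorem, $A_k$ almost surely occurs for arbitrarily large $k$.

The first and last thirds of a Brownian loop $\gamma$ rooted at $0$ are jointly absolutely continuous with respect to initial parts of $\beta$. The remaining parts of $\gamma$ and $\beta$ stay away from $0$. So, for an independent loop $\gamma$, some $A_k$ almost surely occurs with $\gamma$ in place of $\beta$.

On this event, the cluster of $\gamma$ in $\Lc\cup\{\gamma\}$ contains an odd loop of $U_k$, so it meets every section of the $k$-th bulk. On the other hand, $\gamma$ avoids $B_k$. Its closed cluster in $\Lc'\cup\{\gamma\}$ is therefore contained in the set $Z(\Lc')$ of the $k$-th copy, which misses one of these sections. Write $\overline C(\gamma,\Lc)$ for the closed cluster of $\gamma$ in $\Lc\cup\{\gamma\}$, and center the construction at the root of $\gamma$. We have shown that
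\begin{equation}\label{differ}
\Pb\bigl[\overline C(\gamma,\Lc)=\overline C(\gamma,\Lc')\bigr]=0\quad\text{for $\mu$-almost every }\gamma .
\end{equation}

\smallskip
\emph{Conclusion.} Suppose that the theorem fails. Write $\Lc''$ as a function of $W$ and of an independent uniform variable, and enumerate its loops. By fixing the index of a loop and the value of the uniform variable, we obtain a random closed set $F(W)$ which is a closed cluster of $\Lc$ with positive probability. By the Mecke formula,
$$p(\gamma):=\Pb\bigl[\overline C(\gamma,\Lc)=F(W+T_\gamma)\bigr]>0$$
for a set of loops $\gamma$ of positive measure. For such a loop, conditional independence given $\mathcal G$ and Jensen's inequality give
$$\Pb\bigl[\overline C(\gamma,\Lc)=F(W+T_\gamma)=\overline C(\gamma,\Lc')\bigr]\ge p(\gamma)^2>0 .$$
This contradicts \eqref{differ}. \qed

\subsection{Proof of Theorem \ref{thm2}}

Fix $U$ as in Proposition \ref{gadget}. Define $\Lc_N'$ by resampling the loops of $\Lc_N$ that are contained in $U$, conditionally on their occupation density. This leaves $\ell_N$ unchanged, so $(\Lc_N',X_N)$ has the same law as $(\Lc_N,X_N)$.

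Werner \cite{W3} showed that, given the occupation density, the edges crossed an odd number of times form a uniform even subgraph of the edges on which the density does not vanish. For large $N$, the parity of the number of traversals is a $\Z/2\Z$-linear function of this subgraph. It is therefore either zero or uniform. Thus, given $\Lc_N$, the loops of $\Lc_N'$ in $U$ form an even family with probability at least $1/2$.

Along a further subsequence, $(\Lc_N,\Lc_N',X_N)$ converges in law to a triple $(\Lc,\Lc',X)$. A Brownian loop that touches $\partial U$ almost surely leaves $\overline U$, so containment in $U$ and parity pass to the limit. Hence $\Lc$ and $\Lc'$ share the loops that are not contained in $U$, these loops are independent of $(\Lc_U,\Lc_U')$, and $\Pb[\Lc_U'\text{ is even}\mid\Lc_U]\ge1/2$.

Now let $f$ be continuous with compact support. The contribution of the cable-graph loops of diameter at most $\eta$ to the occupation measure tested against $f$ has variance at most $C_f(\eta+1/N)$. This follows from the variance formula in \eqref{laplace}, because the rescaled cable-graph Green's function is at most $C/(|x-y|+1/N)$. The total occupation measures of $\Lc_N$ and $\Lc_N'$ agree. Letting $N\to\infty$ and then $\eta\to0$, we see that $\Lc$ and $\Lc'$ have the same occupation field, and hence so do $\Lc_U$ and $\Lc_U'$.

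By Proposition \ref{gadget}, with positive probability $\Lc_U$ has an odd loop while $\Lc'$ does not span. The closed $\Lc$-cluster of this loop meets the open set $\{t>n\}$ and every section of the bulk, so it is not a closed cluster of $\Lc'$.

Yet $(\Lc,W,X)$ and $(\Lc',W,X)$ have the same law. If $(W,X)$ determined the closed clusters, both soups would have the same closed clusters as a third copy drawn independently given $(W,X)$. This is a contradiction. \qed

\section{Reconstruction at low intensity}\label{S3}

\subsection{Cold points and statement of the main result}

Let $r_k=32^{-k}$. A \emph{site} is a pair $(z,r)$, where $r$ is one of the $r_k$ and $z\in r\Z^3$. Given $\delta>0$, we say that $x\in\R^3$ is \emph{cold} if for all large $k$ there is a site $(z_k,r_k)$ such that
$$|x-z_k|\le4r_k\qquad\text{and}\qquad W\bigl(B(z_k,5r_k)\bigr)\le\delta r_k^2 .$$
The set of cold points depends only on $W$.

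\begin{theorem}\label{thm3}
There exist $\delta>0$ and $\alpha_0>0$ such that for each $\alpha\in(0,\alpha_0]$, almost surely:
\begin{enumerate}
\item[(i)] no loop contains a cold point;
\item[(ii)] distinct clusters have disjoint closures;
\item[(iii)] every non-constant path that contains no cold point lies in a closed cluster.
\end{enumerate}
\end{theorem}

This implies Result B.1. Indeed, by (ii) and (iii), each non-degenerate path component of the set of non-cold points lies in a single closed cluster. By (i), each cluster lies in such a component, and it then has the same closure as that component.

The proof has three steps.
\begin{enumerate}
\item We prove (i) by large deviation estimates.
\item We show that for each $\eps$, the paths without cold points stay in a set $F_\eps$, which consists of an $O(\eps)$-neighborhood of the large loops together with a sparse noise. This uses a recursion of the kind familiar from fractal percolation \cite{CCD}.
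\item The set $F_\eps$ creates false connections between clusters. We show that they disappear at scales much larger than $\eps$. We renormalize an existence and uniqueness event in the style of \cite{AP}, and the contraction comes from a Brownian intersection exponent.
\end{enumerate}

From now on, $\alpha\le1$. A \emph{chain} is a path obtained by concatenating finitely many arcs of loops, each traversed in either direction. Two points are in the same cluster exactly when a chain joins them.

\subsection{Loops avoid cold points}

We first show that there is a universal $\tau>0$ such that almost surely, for every point $x$ of a Brownian path $\beta$ of finite duration,
\begin{equation}\label{warm}
\liminf_{n\to\infty}\frac1n\sum_{k=1}^n r_k^{-2}\,T_\beta(B(x,r_k))\ge\tau ,
\end{equation}
except possibly when $x$ is the final point.

For a time $s$, let $I_k(s)=[i\tau r_k^2,(i+2)\tau r_k^2]$ with $i=\lfloor s/(\tau r_k^2)\rfloor$. For a Brownian motion $\beta$ on $[0,\infty)$, put
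$$\Phi_n(s)=\sum_{k=1}^nr_k^{-1}\operatorname{diam}\beta(I_k(s)).$$
Its mean is at most $C\sqrt\tau\,n$. Its Lipschitz constant for the Cameron--Martin norm is at most
$$C\Bigl\|\sum_{k\le n} r_k^{-1}\one_{I_k(s)}\Bigr\|_2\le C\sqrt{\tau n}.$$
For small $\tau$, Gaussian concentration gives $\Pb[\Phi_n(s)\ge n/2]\le e^{-cn/\tau}$. As $s$ varies in a bounded interval, the sequence $(I_k(s))_{k\le n}$ takes only $O(32^{2n})$ values. So if $\tau$ is small enough, then almost surely $\Phi_n(s)<n/2$ for all these $s$ and all large $n$. For at least half of the indices $k\le n$, the path then stays in $B(\beta(s),r_k)$ during the interval $I_k(s)$, whose length is $2\tau r_k^2$. This proves \eqref{warm}. By absolute continuity and time-reversal, \eqref{warm} also holds at every point of a Brownian loop.

We fix $\delta=\tau/3$. Consider sites $(z_k,r_k)$, $1\le k\le n$, that are within $4r_k$ of a common point, and let $g=\sum_{k\le n}r_k^{-2}\one_{B(z_k,5r_k)}$. By \eqref{laplace},
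$$\operatorname{Var}W(g)\le C\alpha\sum_{j\le k\le n}r_j^{-2}r_k^{-2}\cdot r_k^3r_j\le C\alpha n .$$
Since $e^{-u}-1+u\le u^2/2$ for $u\ge0$, \eqref{laplace} also gives $\Pb[W(g)\le-\delta n]\le e^{-c\delta^2n/\alpha}$. When the common point varies in a bounded set, there are only $O(C^n)$ functions $g$. For small $\alpha$, we conclude that almost surely, for every $x$ and every sequence of sites with $|x-z_k|\le4r_k$,
\begin{equation}\label{noise}
\liminf_{n\to\infty}\frac1n\sum_{k=1}^nr_k^{-2}\,W(B(z_k,5r_k))\ge-\delta .
\end{equation}

Now add an independent loop $\gamma$ to the soup. By \eqref{warm} and \eqref{noise}, at every point of $\gamma$ the corresponding lower limit for $W+T_\gamma$ is at least $2\delta$. So no point of $\gamma$ is cold for $W+T_\gamma$. The Mecke formula gives (i).

\subsection{Cold points block the rest of space}

We use the standard fact that the loops of diameter at least $r$ that meet a ball of radius $Cr$ have finite $\mu$-mass, which does not depend on $r$.

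Call a site $(z,r)$ \emph{quiet} if both of the following hold:
\begin{itemize}
\item no loop with diameter in $[r/32,r)$ meets $B(z,5r)$;
\item the centered occupation of $B(z,5r)$ by the loops of diameter less than $r$ is at most $\delta r^2$.
\end{itemize}
By \eqref{laplace} and Chebyshev's inequality, a site fails to be quiet with probability at most $C\alpha$.

The \emph{children} of $(z,r)$ are the sites $(z',r/32)$ with $|z'-z|\le3r$. No site is $0$-leaky. A site $(z,r)$ is $(j+1)$-leaky if it is not quiet, or if it has two $j$-leaky children at distance at least $r/2$ from each other. These events increase with $j$, and we call their union \emph{leaky}.

Whether $(z,r)$ is $j$-leaky depends only on the loops of diameter less than $r$ that meet $B(z,5r)$. Two children at distance at least $r/2$ are therefore independent, and the probability $p_j$ of being $j$-leaky satisfies $p_{j+1}\le C\alpha+Cp_j^2$. Since $p_0=0$, a site is leaky with probability $O(\alpha)$ as $\alpha\to0$.

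Let $\eps$ be one of the $r_k$. We call the site $(z,\eps)$ \emph{open} if at least one of the following holds:
\begin{itemize}
\item it is leaky;
\item a loop of diameter at least $\eps$ meets $B(z,5\eps)$;
\item a chain joins $\overline B(z,\eps)$ to $\partial B(z,2\eps)$.
\end{itemize}
Let $F_\eps$ be the union of the balls $\overline B(z,\eps)$ over all open sites. By the third condition, $F_\eps$ contains every chain of diameter greater than $4\eps$.

\begin{lemma}\label{block}
Every path of diameter greater than $4\eps$ that contains no cold point lies in $F_\eps$. For small $\alpha$, a given site is open with probability at most $C\alpha$, and a given shell $\{2\rho\le|\cdot-y|\le3\rho\}$ is crossed by a chain with probability at most $C\alpha$.
\end{lemma}

\begin{proof}
Call $(z,r)$ \emph{sealed} if it is not leaky and no loop of diameter at least $r$ meets $B(z,5r)$. For a sealed site we have $W(B(z,5r))\le\delta r^2$, because the large loops contribute only minus their mean.

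Consider a path from $\overline B(z,r)$ to $\partial B(z,2r)$, where $(z,r)$ is sealed. Its two endpoints are within $r/32$ of two children that are at distance at least $r/2$ from each other. One of these children is not leaky, and it is sealed because $(z,r)$ is quiet. A part of the path, possibly reversed, crosses the corresponding shell around this child. Iterating, we obtain sealed sites $(z_k,r_k)$ that converge to a point $x$ of the path, with $|x-z_k|\le3\sum_{j\ge k}r_j\le4r_k$. This point is cold.

A site that is not open is sealed, so the first assertion follows. By (i), chains contain no cold point. Hence a sealed site is almost surely not open, which gives the second assertion. For the third, choose $\eps\in(\rho/160,\rho/5]$. A crossing chain then forces one of a bounded number of sites to be open.
\end{proof}

\subsection{Strands and local configurations}

Let $K\ge2$ be a constant to be chosen. Given $x\in\R^3$ and $R>0$, consider a loop that meets $\overline B(x,30R)$ and is not contained in $B(x,30KR)$. Cut it at its alternating hitting times of the two spheres. We call the pieces that go from the inner sphere to the outer one the \emph{strands} at $(x,R)$.

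Given the remaining pieces, the strands are independent Brownian motions, stopped on the outer sphere and conditioned on their endpoints. The $\mu$-mass of the loops with exactly $j\ge1$ strands is $j^{-1}\operatorname{Tr}P^j$, where $P$ is the kernel of a trip from the inner sphere to the outer one and back. The density of $P$ with respect to the uniform distribution is at most $C/K$, so
\begin{equation}\label{strands}
\mu(\text{loops with $j$ strands})\le(C/K)^j .
\end{equation}

A \emph{local configuration of order $n$ at $(x,R)$} consists of a loop-soup in $B(x,30KR)$ and of $n\ge0$ independent strands with arbitrary prescribed endpoints. In such a configuration, chains may use arcs of the strands, and the strands count as loops of diameter at least $\eps$ in the definition of $F_\eps$.

Now let $R'=R/M$ with $M\ge10^5K$, and let $y\in B(x,11R)$. We can cut the loops and strands of a local configuration at $(x,R)$ in the same way at $(y,R')$. Let $n_y$ be the resulting number of strands at $(y,R')$. Let $\mathcal F_y$ be the $\sigma$-field generated by everything except these strands and the loops contained in $B(y,30KR')$. It determines $n_y$, the endpoints of these strands, and the part of every original loop and strand that lies outside $B(y,30KR')$.

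By the Markov property, given $\mathcal F_y$, the missing data form a local configuration of order $n_y$ at $(y,R')$. For two points at distance greater than $60KR'$, the two configurations are conditionally independent given everything else.

\begin{lemma}\label{twostrands}
There are universal constants $C$ and $\kappa>0$ such that, in every local configuration of order $n$ at $(x,R)$ and for every $y\in B(x,11R)$, the following hold.
\begin{enumerate}
\item[(a)] For $s\le R/10$, the probability that two given strands both meet $\overline B(y,s)$, but do not meet each other outside this ball, is at most $C(s/R)^{3+\kappa}$.
\item[(b)] Given $u\ge1$, if $K$ is large enough, then $\Eb[u^{n_y}]\le C2^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an event that is decided at a stopping time at which the strand is in $B(x,30R)$. By Harnack's inequality, conditioning on the exit point changes its probability by at most a universal factor. We may therefore work with unconditioned Brownian motions.

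(a) Each path hits $\overline B(y,s)$ with probability at most $s/R$. If both do, then each makes an inward and an outward crossing of the shell between the radii $s$ and $R$. Given their endpoints, these four crossings are independent Brownian excursions. Orient them outwards and keep their parts between the hitting times of the radii $2s$ and $R/2$. These parts have bounded densities with respect to Brownian motions.

It follows that the two pairs avoid each other with probability at most $C_\xi(s/R)^\xi$, for every $\xi$ smaller than the three-dimensional intersection exponent $\xi_3(2,2)$. It is known that $\xi_3(2,1)=1$, and that the non-decreasing function $\lambda\mapsto\xi_3(2,\lambda)$ is strictly concave \cite{La1,La2}. Hence $\xi_3(2,2)>1$, and (a) follows.

(b) A given strand contributes at least $j\ge1$ to $n_y$ with probability at most $CM^{-1}K^{1-j}$. For large $K$, it therefore contributes a factor at most $1+Cu/M\le2$ to $\Eb[u^{n_y}]$. By \eqref{strands}, the soup contributes a factor at most $\exp\bigl(\sum_{j\ge1}(Cu/K)^j\bigr)\le e$.
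\end{proof}

\subsection{False connections disappear}

Fix $\eps$, write $F=F_\eps$, and let $R\ge100\eps$. We say that $(x,R)$ is \emph{good} if the following two conditions hold, and \emph{bad} otherwise.
\begin{itemize}
\item[(E)] If $v\in B(x,R)$ is joined to $\partial B(x,2R)$ by a path in $F$, then the component of $v$ in $F\cap B(x,3R)$ contains a chain of diameter at least $R/4$.
\item[(U)] Any two chains of diameter at least $R/4$ that lie in the same component of $F\cap B(x,10R)$ are joined by a chain of the local configuration at $(x,R)$.
\end{itemize}
This event depends only on the local configuration at $(x,R)$. The sets in (E) and (U) are finite unions of convex sets, so they have finitely many components, all path-connected.

The first observation is deterministic: in a good region, every path of $F$ is shadowed by a chain.

\begin{lemma}\label{shadow}
Let $\pi$ be a path in a component of $F$ of diameter greater than $4R$. Suppose that $(y,R)$ is good for every $y\in R\Z^3$ within distance $R$ of $\pi$. Then there is a chain $\chi\subset F$ such that:
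\begin{itemize}
\item $\chi$ passes within $5R$ of every point of $\pi$, and is joined to $\pi$ by a path in $F$;
\item $\chi$ is joined by a chain to every chain of diameter at least $R/4$ that meets $\pi$.
\end{itemize}
The chain $\chi$ and the joining paths all stay within distance $31KR$ of $\pi$.
\end{lemma}

\begin{proof}
Cut $\pi$ at points $v_0,\dots,v_m$ into pieces of diameter at most $R$, and choose $y_i\in R\Z^3$ with $|y_i-v_i|<R$. By (E), the component of $v_i$ in $F\cap B(y_i,3R)$ contains a chain $c_i$ of diameter at least $R/4$. The chains $c_i$ and $c_{i+1}$ lie in the same component of $F\cap B(y_i,10R)$, so (U) joins them.

Let $\chi$ run through all the $c_i$ and all these links. It lies in $F$ because its diameter exceeds $4\eps$. If a chain of diameter at least $R/4$ meets the piece of $\pi$ that starts at $v_i$, then it has a sub-chain of diameter at least $R/4$ that contains the meeting point and lies in $B(y_i,3R)$. By (U), this sub-chain is joined to $c_i$.
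\end{proof}

\begin{proposition}\label{renorm}
One can choose $K$, a power $M$ of $32$, and $H\ge100$ such that the following holds for all small $\alpha$. In the loop-soup in $\R^3$, for all $x$, $\eps$ and $j\ge0$, the pair $(x,HM^j\eps)$ is bad with probability at most $C2^{-j}$.
\end{proposition}

\begin{proof}
Let $e_j$ be the supremum of $4^{-n}\Pb[(x,HM^j\eps)\text{ is bad}]$ over all $x$, all $n$ and all local configurations of order $n$. By scaling, it does not depend on $\eps$. Choose $p\ge2$ such that $(3+\kappa)(1-1/p)>3$. Then fix $K$ so that Lemma \ref{twostrands}(b) holds with $u=4^p$. The constants below may depend on $p$ and $K$, but not on $M$, $H$ or $\alpha$.

\smallskip
\emph{Step 1: the first scale.} Let $R=H\eps$. By Lemmas \ref{block} and \ref{twostrands}(a), outside an event of probability at most $CH^3\alpha+Cn^2H^{-\kappa}$, the following hold for all sites $(z,\eps)$ with $z\in B(x,11R)$:
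\begin{itemize}
\item the site is not open for the soup without the strands;
\item any two strands that meet $\overline B(z,7\eps)$ intersect.
\end{itemize}
In that case, such a site is open exactly when a strand meets $B(z,5\eps)$. The balls $\overline B(z,\eps)$ whose centers lie within $5\eps$ of a given point form a connected set containing that point. So every point of $F\cap B(x,R)$ is joined in $F$ to a nearby strand, and an arc of this strand gives (E).

If the balls of two open sites intersect, then their strands intersect. Also, every chain of diameter at least $R/4$ in $B(x,10R)$ meets a strand, since otherwise it would open a site without the strands. These two facts give (U). Thus
\begin{equation}\label{base}
e_0\le CH^3\alpha+CH^{-\kappa}.
\end{equation}

\smallskip
\emph{Step 2: how a larger scale can be bad.} Let $R=HM^{j+1}\eps$, $R'=R/M$ and $\rho=100KR'$, so that $\rho\le R/1000$. Call $y\in R'\Z^3\cap B(x,11R)$ a \emph{defect} if $(y,R')$ is bad. Define two events in $\mathcal F_y$:
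\begin{itemize}
\item $D_y$: a chain that uses no strand of $(x,R)$ crosses the shell $\{2\rho\le|\cdot-y|\le3\rho\}$.
\item $P_y$: two distinct strands of $(x,R)$ meet $\overline B(y,3\rho)$ but do not meet each other outside this ball.
\end{itemize}
We claim that if $(x,R)$ is bad, then either two defects are at distance greater than $60KR'$, or $D_y\cup P_y$ occurs for some defect $y$.

Assume that neither happens. Let $y$ be a defect, or a point far away if there is none. Lemma \ref{shadow} at scale $R'$ then applies to the paths considered below, as long as they avoid $B(y,\rho)$.

To check (E), take a path in $F$ from $v\in B(x,R)$, stopped on $\partial B(x,2R)$. One of its endpoints is at distance at least $R/2$ from $y$. It therefore has a sub-path of diameter at least $R/2-\rho$ that avoids $B(y,\rho)$. The chain that shadows this sub-path has diameter at least $R/2-\rho-10R'\ge R/4$, and it lies in the component of $v$ in $F\cap B(x,3R)$.

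To check (U), let $c_1$ and $c_2$ be the two chains. Choose $v_i\in c_i$ at distance at least $R/8$ from $y$, and join $v_1$ to $v_2$ by a path $\pi$ in $F\cap B(x,10R)$. If $\pi$ avoids $B(y,\rho)$, then Lemma \ref{shadow} joins $c_1$ to $c_2$.

Otherwise, apply the lemma to the part of $\pi$ before its first visit to $\overline B(y,\rho)$ and to the part after its last visit. Each $c_i$ is then joined to a chain that crosses $\{2\rho\le|\cdot-y|\le3\rho\}$. Since $D_y$ fails, each of these two crossings uses a strand. Since $P_y$ fails, the two strands coincide or intersect. So $c_1$ and $c_2$ are joined, and the claim is proved.

\smallskip
\emph{Step 3: the recursion.} Given $\mathcal F_y$, the point $y$ is a defect with probability at most $4^{n_y}e_j$. By Step 2, a local configuration of order $n$ at $(x,R)$ is bad with probability at most
$$e_j^2\sum_{y,y'}\Eb\bigl[4^{n_y+n_{y'}}\bigr]+e_j\sum_y\Eb\bigl[4^{n_y}\one_{D_y\cup P_y}\bigr].$$
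There are at most $CM^3$ points $y$. Lemmas \ref{block} and \ref{twostrands}(a) give
$$\Pb[D_y\cup P_y]\le C\alpha+Cn^2M^{-3-\kappa}.$$
We apply H\"older's inequality and Lemma \ref{twostrands}(b), and use $n^22^n\le C4^n$. This yields
\begin{equation}\label{rec}
e_{j+1}\le C_1M^6e_j^2+C_1M^3\bigl(\alpha+M^{-3-\kappa}\bigr)^{1-1/p}e_j .
\end{equation}
By the choice of $p$, we can fix $M$ so that the coefficient of $e_j$ is at most $1/4$ for all small $\alpha$. By \eqref{base}, we can then fix $H$ so that $C_1M^6e_0\le1/4$ for all small $\alpha$. Now \eqref{rec} gives $e_j\le2^{-j}e_0$.

In the loop-soup in $\R^3$, the number $n$ of strands at $(x,R)$ satisfies $\Eb[4^n]\le C$ by \eqref{strands}. The proposition follows.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm3}}

By Proposition \ref{renorm}, the following holds almost surely. For every $R$ of the form $HM^{-i}$ and every bounded set, there is an $\eps\le R/100$ such that $(x,R)$ is good for all points $x\in R\Z^3$ in that set. Below, $R$ and $\eps$ are always chosen in this way.

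First, only finitely many clusters of diameter greater than $R$ meet a given ball. Indeed, such a cluster contains a chain of diameter at least $R/4$ in a component of one of finitely many sets $F_\eps\cap B(x,10R)$. By (U), each component can serve at most one cluster.

Next, suppose that a point $v$ belongs to the closures of two clusters. Take $R$ smaller than both diameters, and $x\in R\Z^3$ within distance $R$ of $v$. Each of the two clusters contains chains of diameter at least $R/4$ in $B(x,3R)$ that start arbitrarily close to $v$. These chains lie in $F_\eps$, which is a locally finite union of closed balls. Hence $v\in F_\eps$, and the chains that start close enough to $v$ lie in the component of $v$ in $F_\eps\cap B(x,10R)$. By (U), the two clusters coincide. This proves (ii).

Finally, let $\pi$ be a non-constant path without cold points. For every small $R$, Lemma \ref{block} shows that $\pi\subset F_\eps$, and Lemma \ref{shadow} provides a cluster that passes within $5R$ of every point of $\pi$. These clusters meet a fixed ball and have diameters bounded from below, so there are only finitely many of them. One of them therefore works for arbitrarily small $R$, and its closure contains $\pi$. This proves (iii). \qed

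\subsection{Further comments}

Theorems \ref{thm1} and \ref{thm3} show that the infimum $\alpha_*$ of the intensities at which $W$ fails to determine the closed clusters satisfies
$$0<\alpha_*\le1/2 .$$
We do not know whether $\alpha_*=1/2$, nor whether reconstruction fails at every intensity in $(\alpha_*,1/2)$. The crossing estimate \eqref{gap} remains true below $1/2$ by monotonicity. What Section \ref{S2} lacks there is a replacement for Lemma \ref{even}, whose proof is Gaussian.

\end{document}
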